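\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Sharp Strichartz estimates on the disc]{Sharp Strichartz estimates for the Schr\"odinger equation on the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study space-time $L^p$ estimates for the Schr\"odinger equation on the unit disc with the Dirichlet condition, on a time interval of length one and without any symmetry assumption. We determine the optimal number of derivatives, up to the endpoint, for $2\leq p\leq 22/5$ and for $p\geq 6$. In particular, the $L^4$ estimate holds with any loss greater than $1/6$, which is the value forced by whispering gallery modes. The proof treats the Bessel expansion of the solution as an oscillatory sum, as Taira did on product cones, and estimates this sum by decoupling.
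\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $\D\subset\R^2$ be the unit disc, let $\Delta$ be the Dirichlet Laplacian on $\D$, and put $\|f\|_{H^s_D}=\|(-\Delta)^{s/2}f\|_{L^2(\D)}$. We ask how many derivatives $s$ are needed in the Strichartz estimate
\begin{align}\label{eq:Str}
\|e^{it\Delta}f\|_{L^q([0,1];L^p(\D))}\leq C\|f\|_{H^s_D}.
\end{align}
Our aims are:
\begin{itemize}
\item To find the optimal loss for $p=q=4$, and more generally for $p=q\leq 22/5$.
\item To show that for $p=q\geq 6$ the disc loses only an arbitrarily small number of derivatives in comparison with the plane.
\item To deduce local well-posedness in $H^s_D$ for all $s<1$ above the scaling exponent, for odd power nonlinearities of degree at least seven.
\end{itemize}

We first describe what was known. On the flat torus $\T^2$, the $L^4_{t,x}$ estimate holds for every $s>0$ (Bourgain \cite{B}; see Bourgain--Demeter \cite{BD} for general tori). On a closed surface it holds with $s=1/4$, and on the sphere the threshold is $1/8$ (Burq--G\'erard--Tzvetkov \cite{BGT2}). On the disc, eigenfunctions concentrating at the boundary force $s\geq 1/6$. These are the modes with which Burq--G\'erard--Tzvetkov \cite{BGT1} proved the instability of the cubic equation below $H^{1/3}$.

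In the positive direction, Anton \cite{A} obtained $s>3/8$ on general smooth planar domains, and Blair--Smith--Sogge \cite{BSS1} obtained $s=1/3$. For $p=q\geq5$, their later paper \cite{BSS2} gives $s=1-3/p$, whereas scaling only requires $s\geq 1-4/p$. Ivanovici \cite{I} proved finer semiclassical estimates in a model convex domain. All these arguments work at frequency $\La$ on time intervals of length at most $\La^{-1}$ and then add up the intervals. Such a procedure cannot go below $s=1/4$ for $p=q=4$. For radial data there are no whispering gallery modes, and Tzvetkov \cite{Tz} proved the $L^4$ estimate for every $s>0$. For general data on the disc, the optimal loss was, as far as we know, not determined for any $2<p=q<\infty$. For the wave equation in convex domains, see \cite{IS} and the references there.

Define
\begin{align*}
s(p):=\left\{\begin{aligned}
&\frac13-\frac{2}{3p}&&\text{for}\quad 2\leq p\leq \frac{22}{5},\\
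&\frac34-\frac{5}{2p}&&\text{for}\quad \frac{22}{5}\leq p\leq 6,\\
&1-\frac4p&&\text{for}\quad 6\leq p\leq\infty.
\end{aligned}\right.
\end{align*}

\begin{thm}\label{thm:main}
Let $2\leq p\leq\infty$ and $s>s(p)$. Then \eqref{eq:Str} holds with $q=p$. In particular,
\begin{align*}
\|e^{it\Delta}f\|_{L^4([0,1]\times\D)}\leq C_\e\|f\|_{H_D^{\frac16+\e}},\qquad
\|e^{it\Delta}f\|_{L^6([0,1]\times\D)}\leq C_\e\|f\|_{H_D^{\frac13+\e}}.
\end{align*}
\end{thm}

The matching lower bounds come from two well-known examples. We include the short proof.

\begin{thm}\label{thm:opt}
Let $2\leq p,q\leq\infty$. If \eqref{eq:Str} holds, then
\begin{align*}
s\geq\max\left(\frac13-\frac{2}{3p},\ 1-\frac2p-\frac2q\right).
\end{align*}
Hence the exponent $s(p)$ is optimal for $2\leq p\leq 22/5$ and for $6\leq p\leq\infty$.
\end{thm}

\begin{rem}
For $22/5<p<6$ we do not determine the optimal exponent. The gap between the two theorems is largest at $p=5$, where the threshold lies between $1/5$ and $1/4$. We also leave open the endpoint $s=s(p)$.
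\end{rem}

\begin{cor}\label{cor:main}
$(i)$ Let $2\leq p\leq 22/5$, $q\geq2$ and $\frac1q\geq\frac56\left(\frac12-\frac1p\right)$. Then \eqref{eq:Str} holds for $s>\frac13-\frac2{3p}$ and fails for $s<\frac13-\frac{2}{3p}$. In particular, the optimal loss for the admissible pairs $\frac1p+\frac1q=\frac12$ with $q\geq 11/3$ is $\frac{2}{3q}$.

\noindent$(ii)$ Let $q\geq6$ and $\frac2q+\frac1p\leq\frac12$. Then \eqref{eq:Str} holds for $s>1-\frac2p-\frac2q$ and fails for $s<1-\frac2p-\frac2q$.

\noindent$(iii)$ Let $m\geq2$ be an integer and $\max\left(\frac7{11},1-\frac1m\right)<s<1$. There is $q>2m$ with the following property. For $f\in H^s_D$, the problem
\begin{align*}
i\pa_tu+\Delta u=\pm|u|^{2m}u,\qquad u(0)=f
\end{align*}
has a unique solution in $C([0,T];H^s_D)\cap L^q([0,T];L^\infty(\D))$, where $T>0$ depends only on a bound for $\|f\|_{H^s_D}$. The solution is a Lipschitz function of $f$ on bounded sets.
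\end{cor}

\begin{rem}
The loss in $(i)$ is half of the loss $\frac4{3q}$ in \cite{BSS1}. In $(iii)$, the scaling exponent is $1-\frac1m$, and the estimates of \cite{BSS2} require $s>1-\frac1{2m}$. Well-posedness of the cubic equation down to $H^{1/3}$ would need a bilinear version of Theorem \ref{thm:main}, which we do not prove.
\end{rem}

The proof has some features in common with the method of Taira \cite{T} for product cones, which builds on Taira--Tamori \cite{TT} (see also \cite{JZ} for a microlocal approach to general cones). There, a series of Bessel functions is regarded as an oscillatory sum in which the order is a continuous frequency variable. The sum is split into the zones before, at and beyond the turning point, and symbolic estimates show that the growth of the amplitude at the turning point is paid for by the small size of that zone. The integrality of the order enters through Poisson summation, and the resulting integrals are evaluated by stationary phase.

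We split the sum in a similar way and use the Bessel bound \eqref{eq:Airy} from \cite{TT,T}, but we estimate the pieces by decoupling. On the disc, Poisson summation in the two quantum numbers produces one term for each billiard path, and at time $t\sim1$ there are too many paths to estimate separately. We therefore use the phase and the integrality in an averaged form, in two stages. First, we regard the radius as the evolution variable. The phase of the Bessel function is then an elliptic dispersion relation in the angular momentum and the energy, so the sum decouples into small cells. Second, on each cell, a translation in time reproduces the periodic variable dual to the radial quantum number. This lets us use the lattice structure of the spectrum over the whole time interval.

The main outside input is the decoupling theorem of \cite{BD}. Its variable coefficient version, Proposition \ref{prop:vardec}, is a variant of results in \cite{BHS,ILX} and is proved by the iteration of Pramanik--Seeger \cite{PS}. The second stage is close in spirit to the work of Fu--Guth--Maldague \cite{FGM} on short Dirichlet sequences. The description of the spectrum of the disc by a lattice and the Bessel phase is classical; see \cite{CdV,FLPS}.

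\subsection{Expression of the solution}

For $j=(\nu,k)\in\Z^2$ with $\nu\geq0$ and $k\geq1$, let $\la_j$ be the $k$-th positive zero of $J_\nu$, and put
\begin{align*}
E_j=\la_j^2,\qquad \mu_j=\nu/\la_j,\qquad \varphi_j(r)=c_jJ_\nu(\la_jr).
\end{align*}
The constant $c_j>0$ is chosen so that the eigenfunctions $\varphi_j(r)e^{\pm i\nu\theta}$ have norm one. By the symmetry $\theta\mapsto-\theta$, it is enough to treat the plus sign. For powers of two $\La\gg1$ and $\delta\leq1$, let
\begin{align*}
\cM=\{j\mid \La\leq\la_j<2\La,\ \delta/2<1-\mu_j\leq\delta\},
\end{align*}
and set
\begin{align*}
K=\La\delta^{\frac32},\qquad b_0=\La^{\frac12}\delta^{-\frac14},\qquad b_1=\La\delta^{\frac12}=K^{\frac12}b_0.
\end{align*}
By Proposition \ref{prop:zeros}, $\cM$ is empty unless $\delta\gtrsim\La^{-2/3}$, which we assume from now on. For $j\in\cM$ we have $k\sim K\gtrsim1$ and $c_j\lesssim b_0$.

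We write $X\lessapprox Y$ if $X\leq C_\e\La^\e Y$ for every $\e>0$. We denote by $\|\cdot\|_p$ the $L^p$ norm on a torus $\T^d=(\R/2\pi\Z)^d$ with its probability measure, by $\|a\|$ the $\ell^2$ norm of a sequence, and by $\osc$ the maximum minus the minimum of a quantity over the set under discussion.

Put $\xi_j=(\nu,\lfloor E_j\rfloor)\in\Z^2$. These points are distinct for $j\in\cM$, by Lemma \ref{lem:E} below. Define
\begin{align}\label{eq:U}
U_a(x,r)=\sum_{j\in\cM}a_j\varphi_j(r)e^{i\xi_j\cdot x}\qquad(x\in\T^2,\ 0<r\leq1).
\end{align}
If $f=\sum_{j\in\cM}a_j\varphi_j(r)e^{i\nu\theta}$ and $a^{(n)}_j=(E_j-\lfloor E_j\rfloor)^na_j$, then
\begin{align}\label{eq:round}
e^{it\Delta}f=\sum_{n=0}^\infty\frac{(-it)^n}{n!}U_{a^{(n)}}((\theta,-t),r),\qquad \|a^{(n)}\|\leq\|a\|.
\end{align}
Thus it is enough to study the periodic sum \eqref{eq:U}. Sections \ref{sec:cell} and \ref{sec:all} prove the following estimate.

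\begin{prop}\label{prop:main}
For $4\leq p\leq6$,
\begin{align*}
\int_0^1\|U_a(\cdot,r)\|_p^p\,r\,dr\lessapprox \La^{\frac{3p-10}{4}}\delta^{\frac{5p-22}{8}}\|a\|^p.
\end{align*}
\end{prop}

\section{Estimates of the sum over a cell}\label{sec:cell}

For a finite set $\Xi\subset\Z^d$, let $S_p(\Xi)$ be the best constant in
\begin{align*}
\Big\|\sum_{\xi\in\Xi}a_\xi e^{i\xi\cdot x}\Big\|_p\leq S_p(\Xi)\|a\|.
\end{align*}
It is increasing and subadditive in $\Xi$. For $\cB\subset\cM$ we write $S_p(\cB)=S_p(\{\xi_j\mid j\in\cB\})$.

\begin{prop}\label{prop:cell}
Let $2\leq p\leq6$, $A\geq1$ and $A^{-1}b_0\leq b\leq Ab_1$. If $\osc\la_j\leq Ab$ and $\osc\mu_j\leq A/b$ on $\cB\subset\cM$, then
\begin{align*}
S_p(\cB)^p\lessapprox A^CK^{\frac{p-2}{4}},
\end{align*}
where $C$ is an absolute constant.
\end{prop}

Proposition \ref{prop:zeros} extends $E_j$ to a smooth function $E(\nu,\kappa)=\la(\nu,\kappa)^2$ of real $\nu\geq0$, $\kappa\geq1$. Let $\Omega$ be a convex region of the form
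\begin{align*}
\Omega=\{\nu\geq0,\ \kappa\geq1,\ \kappa\sim K,\ \nu+\kappa\sim\La\}
\end{align*}
which contains $\tau j$ for all $j\in\cM$ and $1\leq\tau\leq2$. On $\Omega$ we have $\la\sim\La$ and $1-\nu/\la\sim\delta$. For $u=(u_\nu,u_\kappa)\in\R^2$, put $|u|_*=|u_\nu|/\La+|u_\kappa|/K$.

\begin{lem}\label{lem:E}
Write $E=\nu^2+G$. On $\Omega$, we have $\pa_\kappa E\sim b_0^2$ and
\begin{align}\label{eq:G}
|d^nG(u_1,\dots,u_n)|\lesssim\La^2\delta\,|u_1|_*\cdots|u_n|_*\qquad(1\leq n\leq3).
\end{align}
Moreover, at each $j\in\cM$, the second derivative of $E$ in the direction $j/|j|$ is comparable to $1$.
\end{lem}

\begin{proof}
The first two claims are Proposition \ref{prop:zeros} $(ii)$, since $G\sim\La^2\delta$ and $G/\kappa\sim b_0^2$.

For the last claim, let $j=(\nu,k)$ and $\phi(\tau)=E(\tau j)$ for $1\leq\tau\leq2$. The phase $h$ in \eqref{eq:h} is homogeneous of degree one. By Proposition \ref{prop:zeros} $(i)$, both $h(\la(\tau j),\tau\nu)$ and $h(\tau\la_j,\tau\nu)$ equal $\pi\tau k+O(1)$. Between these two points, $\pa_zh\sim\delta^{1/2}$. Hence $\la(\tau j)=\tau\la_j+O(\delta^{-1/2})$, and
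\begin{align*}
\phi(\tau)=\tau^2\la_j^2+O(\La^{4/3}).
\end{align*}
By \eqref{eq:G}, $\phi'''=O(\La^2)$. Comparing $\phi''(1)$ with the second difference quotient of step $\La^{-1/6}$, we get $\phi''(1)=2\la_j^2+O(\La^{11/6})$. Since $|j|\sim\La$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cell}]
After replacing $b$ by a number within a factor $A$ of it and covering $\cB$ by $O(A^4)$ sets, we may assume that
\begin{align*}
b_0\leq b\lesssim b_1,\qquad\osc\la_j\leq b,\qquad\osc\mu_j\leq1/b.
\end{align*}
Put $\gamma=\frac12-\frac1p$. Cut $\cB$ into $O(b/b_0)$ slabs on which $\lfloor E_j\rfloor$ varies by at most $\La b_0$. By Lemma \ref{lem:dec} $(i)$, this costs $(b/b_0)^\gamma$. Since $b_1/b_0=K^{1/2}$, it remains to prove
\begin{align}\label{eq:cellgoal}
S_p(\cB)\lessapprox(b_1/b)^\gamma\quad\text{if}\quad\osc\la_j\lesssim b_0,\quad\osc\mu_j\leq1/b.
\end{align}

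Fix $j_*=(\nu_*,k_*)\in\cB$, and let $h_1(\mu)=h(1,\mu)$. We have
\begin{align}\label{eq:lattice}
\nu=\la_j\mu_j,\qquad \pi k=\la_jh_1(\mu_j)+O(1),
\end{align}
and $h_1=O(\delta^{3/2})$, $h_1'=O(\delta^{1/2})$ on the range of $\mu_j$. Hence, for $j\in\cB$,
\begin{align}\label{eq:size}
|\nu-\nu_*|\lesssim b_0,\qquad|k-k_*|\lesssim K^{\frac12},\qquad|j-j_*|_*\lesssim K^{-\frac12}.
\end{align}

\smallskip
\noindent\emph{Step 1: the variable dual to $k$.}
By Taylor's formula at $j_*$, Lemma \ref{lem:E} and \eqref{eq:size}, we can write
\begin{align*}
\lfloor E_j\rfloor=\alpha_0+\alpha_1\nu+\alpha_2k+\beta_j,\qquad\alpha_2\sim b_0^2,\qquad|\beta_j|\lesssim b_0^2+\La^2\delta/K\sim b_0^2.
\end{align*}
Let $g(x)=\sum_{j\in\cB}a_je^{i\xi_j\cdot x}$. For $0\leq\omega\leq2\pi$,
\begin{align*}
g\Big(x_1-\frac{\alpha_1\omega}{\alpha_2},\,x_2+\frac{\omega}{\alpha_2}\Big)
=e^{i\alpha_0\omega/\alpha_2}\sum_{n=0}^\infty\frac{(i\omega)^n}{n!}\sum_{j\in\cB}a_j\Big(\frac{\beta_j}{\alpha_2}\Big)^ne^{i(\xi_j\cdot x+k\omega)}.
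\end{align*}
The left side has the same $L^p(\T^2)$ norm as $g$. Taking the $L^p$ norm in $(x,\omega)\in\T^3$, we obtain
\begin{align*}
S_p(\cB)\lesssim S_p^*(\cB):=S_p\big(\{(\nu,k,\lfloor E_j\rfloor)\mid j\in\cB\}\big).
\end{align*}

\smallskip
\noindent\emph{Step 2: across the ray through $j_*$.}
Let $v=j_*/|j_*|$, let $v^\perp$ be a unit vector orthogonal to $v$, and put $X=v\cdot j$ and $Y=v^\perp\cdot j$. By \eqref{eq:lattice},
\begin{align*}
\pi(\nu_*k-k_*\nu)=\la_j\la_{j_*}\big(\mu_{j_*}h_1(\mu_j)-\mu_jh_1(\mu_{j_*})\big)+O(\La)=O\big(\La^2\delta^{\frac12}/b+\La\big).
\end{align*}
Thus $|Y|\lesssim b_1/b$. By Lemma \ref{lem:dec} $(i)$, we may restrict to $\osc Y\leq1$ at the cost of $(b_1/b)^\gamma$. To prove \eqref{eq:cellgoal}, we now show that $S_p^*\lessapprox1$ for such a set.

\smallskip
\noindent\emph{Step 3: along the ray.}
We have $|v|_*\lesssim1/\La$, $|v^\perp|_*\lesssim1/K$ and $\osc X\lesssim b_0$. By \eqref{eq:G} and \eqref{eq:size}, $d^2E(v,v)$ varies by $O(\delta K^{-1/2})=O(\La^{-1/2})$ on $\cB$. Hence Lemma \ref{lem:E} gives, at every point of $\cB$,
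\begin{align*}
d^2E(v,v)\sim1,\qquad d^2E(v,v^\perp)=O(\delta^{-\frac12}),\qquad d^2E(v^\perp,v^\perp)=O(\delta^{-2}).
\end{align*}
Consider a subset with $\osc X\leq L$, where $\delta^{-1}\leq L\lesssim b_0$, and expand $E$ to second order at one of its points. By \eqref{eq:G}, the remainder is bounded by a multiple of
\begin{align*}
\La^2\delta\Big(\frac L\La+\frac1K\Big)^3\lesssim\frac{\delta L^3}{\La}+\frac{1}{\delta^2K}\lesssim\frac L\delta.
\end{align*}
The terms involving $d^2E(v,v^\perp)$ and $d^2E(v^\perp,v^\perp)$ are also $O(L/\delta)$. So, on this subset,
\begin{align*}
\lfloor E_j\rfloor-\alpha Y=q(X)+O(L/\delta)
\end{align*}
for a constant $\alpha$ and a quadratic polynomial $q$ with $q''\sim1$. By Lemma \ref{lem:dec} $(iii)$ with $L_0=\delta^{-1}$, we may assume $\osc X\leq\delta^{-1}$.

\smallskip
\noindent\emph{Step 4: fixed $k$.}
The second component of $v$ is $O(\delta^{3/2})$. Hence we now have $\osc k\lesssim1$ and $\osc\nu\lesssim\delta^{-1}$, and we may fix $k$. By \eqref{eq:G}, $\pa_\nu^2G=O(\delta)$. On a subset with $\osc\nu\leq L$, where $1\leq L\lesssim\delta^{-1}$, the number $\lfloor E_j\rfloor$ therefore differs from $\nu^2$ by an affine function of $\nu$ plus $O(1+\delta L^2)=O(L)$. Lemma \ref{lem:dec} $(iii)$ with $L_0=1$ reduces the set to at most two points. This proves \eqref{eq:cellgoal}.
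\end{proof}

\section{Estimates of the full sum}\label{sec:all}

In this section $4\leq p\leq6$. We denote the constant in Proposition \ref{prop:main} by
\begin{align*}
M=\La^{\frac{3p-10}{4}}\delta^{\frac{5p-22}{8}}.
\end{align*}
Since $\#\cM\lesssim\La^2$, we may discard all terms whose amplitude is $O(\La^{-N})$ for every $N$.

\subsection{Decomposition of the sum}

We begin with the region where the argument of the Bessel function is bounded.

\begin{lem}\label{lem:centre}
We have $\int_0^{8/\La}\|U_a(\cdot,r)\|_p^p\,r\,dr\lessapprox M\|a\|^p$.
\end{lem}

\begin{proof}
Let $A=\La^\e$ with $\e>0$ small. Since $|J_\nu(\la_jr)|\leq\min(1,8^\nu/\nu!)$ here, we may discard the modes with $\nu>A$. If any mode remains, then $\delta=1$, and Proposition \ref{prop:cell} applies to the remaining modes with $b=\La$. The integral is therefore $\lessapprox A^C\La^{-2}\La^{p/2}\La^{(p-2)/4}\|a\|^p=A^CM\|a\|^p$.
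\end{proof}

From now on, $r\in[\rho,2\rho]$, where $\rho$ is a power of two with $8/\La\leq\rho\leq1/2$. We set
\begin{align*}
Q_j(r)=E_j-\frac{\nu^2}{r^2},\qquad P_0=\La^{\frac23}\rho^{-\frac13}.
\end{align*}
The function $Q_j$ is nondecreasing, and it vanishes at the turning point of $\varphi_j$. Take $\chi_0\in C^\infty(\R;[0,1])$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$. Then $\chi(y)=\chi_0(y)-\chi_0(4y)$ is supported in $[1/4,4]$, and
\begin{align}\label{eq:decomp}
U_a=V_0+\sum_{P\in\{2P_0,4P_0,\dots\}}V_P,
\end{align}
where $V_0$ and $V_P$ are obtained by inserting $\chi_0(Q_j(r)/P_0^2)$ and $\chi(Q_j(r)/P^2)$ in \eqref{eq:U}. Since $Q_j(r)\leq Q_j(1)\leq4\La^2\min(1,2\delta)$, only those $P$ with $P\leq4\La$ and $P\leq6b_1$ occur.

For $P_0\leq P\leq4\La$, we use the scales
\begin{align*}
w=\frac{\rho P^2}{\La^2},\qquad R=wP=\Big(\frac{P}{P_0}\Big)^3\geq1,\qquad b=PR^{-\frac12}=\La(\rho P)^{-\frac12}.
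\end{align*}
Here $P$ is the radial momentum, $w$ is the width of the layer in which a mode has this momentum, and $R$ is the number of oscillations across the layer, up to constants. We shall bound each term of \eqref{eq:decomp} by means of
\begin{align*}
M(P)=\rho w\Big(\frac{b_0^2}{\rho P}\Big)^{\frac p2}R^{\frac{p-4}{2}}K^{\frac{p-2}{4}}
=\delta^{-1}\Big(\frac{b_0^2P^2}{\La^2}\Big)^{\frac{p-4}{2}}K^{\frac{p-2}{4}}.
\end{align*}
The second expression shows that the large amplitude near the turning point is compensated by the other factors. Substituting the values of $b_0$, $b_1$ and $K$, we get
\begin{align}\label{eq:MP}
M(P)=(P/b_1)^{p-4}M.
\end{align}

\subsection{Properties of the phase function and the amplitude}

\begin{lem}\label{lem:geom}
Let $A\geq1$ and $P_0\leq P\leq4\La$.

\noindent$(i)$ For $j\in\cM$, the set $\{r\in[\rho,2\rho]\mid|Q_j(r)|\leq AP^2\}$ has measure $O(Aw)$.

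\noindent$(ii)$ Suppose that $P\leq Ab_1$. Let $r_0\in[\rho,2\rho]$, and suppose that on $\cB\subset\cM$
\begin{align*}
|Q_j(r_0)|\leq AP^2,\qquad\osc\nu\leq A\rho b,\qquad\osc Q_j(r_0)\leq APb.
\end{align*}
Then $S_p(\cB)^p\lessapprox A^CK^{\frac{p-2}{4}}$.
\end{lem}

\begin{proof}
$(i)$ If $AP^2\geq\La^2/2$, then $\rho\leq2Aw$. Otherwise the set is an interval on which $\nu^2/r^2\geq\La^2/2$, and so $Q_j'\gtrsim\La^2/\rho$ there.

$(ii)$ We write $Q_j=Q_j(r_0)$. From $E_j=Q_j+\nu^2/r_0^2$ we get $\nu\lesssim A^{1/2}\rho\La$ and $\osc E_j\lesssim A^2\La b$. Hence $\osc\la_j\lesssim A^2b$. Note that $1/b=\rho Pb/\La^2$. If $AP^2\geq\La^2/2$, then
\begin{align*}
\osc\mu_j\lesssim A^3\rho b/\La\lesssim A^4/b.
\end{align*}
Otherwise $|Q_j|\leq E_j/2$, and the identity $\mu_j=r_0(1-Q_j/E_j)^{1/2}$ gives
\begin{align*}
\osc\mu_j\lesssim\rho\,\osc(Q_j/E_j)\lesssim A^3\rho Pb/\La^2=A^3/b.
\end{align*}
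Finally, $b\leq P\leq Ab_1$ and $b\geq\La(Ab_1)^{-1/2}=A^{-1/2}b_0$. So Proposition \ref{prop:cell} applies.
\end{proof}

Now fix one of the values $P>P_0$ in \eqref{eq:decomp}, and put $c=2^{-10}$. Divide $[\rho,2\rho]$ into equal intervals $I=[r_0,r_0+|I|]$ with $cw/2\leq|I|\leq cw$. Let $\cB_I$ be the set of $j\in\cM$ such that $\chi(Q_j(r)/P^2)\neq0$ for some $r\in I$. For $j\in\cB_I$ we have $\nu\leq4\La\rho$, hence $0\leq Q_j'\leq32\La^2/\rho$, and therefore
\begin{align}\label{eq:QonI}
P^2/8\leq Q_j(r)\leq8P^2\qquad(r\in I).
\end{align}
For $\xi=(\xi^1,\xi^2)\in\R^2$, we define the phase, wherever the radicand is positive, by
\begin{align*}
\Phi(r,\xi)=\int_{r_0}^r\Big(\xi^2-\frac{(\xi^1)^2}{y^2}\Big)^{\frac12}dy.
\end{align*}
Here $\xi^1$ and $\xi^2$ denote the components of $\xi$.

\begin{lem}\label{lem:phase}
$(i)$ For $j\in\cB_I$ and $r\in I$,
\begin{align*}
\chi(Q_j(r)/P^2)\varphi_j(r)=\sum_\pm\alpha_j^\pm(r)e^{\pm i\Phi(r,\xi_j)},\qquad
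|\alpha^\pm_j|+w|\pa_r\alpha^\pm_j|\lesssim b_0(\rho P)^{-\frac12}.
\end{align*}

\noindent$(ii)$ Let $0\leq\nu_0\leq4\La\rho$, and define affine coordinates $\zeta=\zeta(\xi)$ by
\begin{align*}
\xi^1=\nu_0+c\rho P\zeta_1,\qquad\xi^2=\frac{2\nu_0\xi^1-\nu_0^2}{r_0^2}+P^2\Big(\frac1{16}+16\zeta_2\Big).
\end{align*}
If $j\in\cB_I$ and $\nu_0\leq\nu<\nu_0+c\rho P$, then $\zeta(\xi_j)\in[0,1)^2$. Moreover,
\begin{align*}
\Phi(r_0+|I|z,\xi)=R\psi(z,\zeta)\qquad(z\in[0,1],\ \zeta\in[0,1]^2),
\end{align*}
where $\psi$ satisfies the assumptions of Proposition \ref{prop:vardec} with an absolute constant.
\end{lem}

\begin{proof}
$(i)$ We use $J_\nu=\operatorname{Re}H^{(1)}_\nu$ and Proposition \ref{prop:Hankel}, with argument $\la_jr$ and $\varpi=rQ_j(r)^{1/2}\sim\rho P$. We have $w|\pa_r\varpi|\lesssim\varpi$ and $w|Q_j'|\lesssim P^2$. Hence $c_j\chi(Q_j/P^2)\cH(\varpi,\nu)$ satisfies the stated bound. Also $\pa_r[h(\la_jr,\nu)]=Q_j(r)^{1/2}$, which differs from $\pa_r\Phi(r,\xi_j)$ by $O(1/P)=O(1/w)$. So the difference of the two phases can be put into the amplitude.

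$(ii)$ Let $r=r_0+|I|z$. The function $q=P^{-2}(\xi^2-(\xi^1)^2/r^2)$ is given by
\begin{align*}
q=\frac1{16}+16\zeta_2-\frac{c^2\rho^2}{r_0^2}\zeta_1^2+\Big(\frac{\xi^1}{\La\rho}\Big)^2\frac{\La^2\rho^2}{P^2}\Big(\frac1{r_0^2}-\frac1{r^2}\Big).
\end{align*}
The first claim follows from this formula at $z=0$ and from \eqref{eq:QonI}. Now $\xi^1/(\La\rho)$ is an affine function of $\zeta_1$ with bounded coefficients. Since $|I|\leq cw\leq\rho$, the factor $\La^2\rho^2P^{-2}(r_0^{-2}-r^{-2})$ is nonnegative, and it is bounded together with its derivatives in $z$. Thus $q\geq1/32$ on $[0,1]^3$, and all derivatives of $q$ are bounded. We have $\pa_z\psi=(|I|/w)\sqrt q$, and
\begin{align*}
D_\zeta^2\sqrt q=\frac{D_\zeta^2q}{2q^{1/2}}-\frac{\nabla_\zeta q\otimes\nabla_\zeta q}{4q^{3/2}},\qquad
D^2_\zeta q=\begin{pmatrix}-2c^2\rho^2/r^2&0\\0&0\end{pmatrix},\qquad\pa_{\zeta_2}q=16.
\end{align*}
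This matrix is negative semidefinite, and its determinant is $64c^2\rho^2/(r^2q^2)\sim1$. So it is uniformly negative definite.
\end{proof}

\subsection{Estimates at and beyond the turning point}

\begin{prop}\label{prop:V0}
We have $\int_\rho^{2\rho}\|V_0(\cdot,r)\|_p^p\,r\,dr\lessapprox M\|a\|^p$.
\end{prop}

\begin{proof}
Let $A=\La^\e$ with $\e>0$ small, and let $z=\la_jr\geq8$. Note that $\rho P_0=(\La\rho)^{2/3}\sim z^{2/3}$. If $Q_j(r)<-AP_0^2$, then $\nu^2-z^2\gtrsim Az^{4/3}$, and so $\nu-z\gtrsim A^{1/2}z^{1/3}$. By \eqref{eq:Airy}, these terms can be discarded. The remaining modes belong to
\begin{align*}
\cB(r)=\{j\in\cM\mid-AP_0^2\leq Q_j(r)\leq4P_0^2\},
\end{align*}
and \eqref{eq:Airy} gives $|\varphi_j(r)|\lesssim b_0(\rho P_0)^{-1/2}$.

We may assume that $\cB(r)$ is nonempty for some $r$. Then
\begin{align}\label{eq:P0}
P_0\lesssim Ab_1.
\end{align}
Indeed, this is clear if $\delta=1$. If $\delta\leq1/2$, then $\La/2\leq\nu\lesssim A^{1/2}\rho\La$, so that $P_0\lesssim A\La^{2/3}\lesssim Ab_1$.

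On $\cB(r)$ we have $\lfloor E_j\rfloor=(\nu/r)^2+O(AP_0^2)$. By Lemma \ref{lem:dec} $(ii)$, we can decouple into intervals of $\nu/r$ of length $A^{1/2}P_0$. Lemma \ref{lem:geom} $(ii)$ applies to each piece, with $P=b=P_0$ and a constant $O(A)$. Hence
\begin{align*}
S_p(\cB(r))^p\lessapprox A^CK^{\frac{p-2}{4}}.
\end{align*}
By Lemma \ref{lem:geom} $(i)$,
\begin{align*}
\int_\rho^{2\rho}\Big(\sum_{j\in\cB(r)}|a_j|^2\Big)^{\frac p2}dr\lesssim Aw\|a\|^p,
\end{align*}
where $w$ corresponds to $P=P_0$. Since $R=1$ in this case, the integral in the statement is $\lessapprox A^CM(P_0)\|a\|^p$. We conclude by \eqref{eq:MP} and \eqref{eq:P0}, because $\e$ is arbitrary.
\end{proof}

\subsection{Estimates for the oscillatory terms via decoupling}

\begin{prop}\label{prop:VP}
For each $P>P_0$ in \eqref{eq:decomp}, $\int_\rho^{2\rho}\|V_P(\cdot,r)\|_p^p\,r\,dr\lessapprox M\|a\|^p$.
\end{prop}

\begin{proof}
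Fix an interval $I$ and a sign. We first prove that, for every sequence $(d_j)_{j\in\cB_I}$,
\begin{align}\label{eq:model}
\int_I\Big\|\sum_{j\in\cB_I}d_je^{i(\xi_j\cdot x\pm\Phi(r,\xi_j))}\Big\|_p^pdr\lessapprox wR^{\frac{p-4}{2}}K^{\frac{p-2}{4}}\|d\|^p.
\end{align}
By \eqref{eq:QonI}, $\lfloor E_j\rfloor=(\nu/r_0)^2+O(P^2)$ on $\cB_I$. We apply Lemma \ref{lem:dec} $(ii)$ for each $r$, and then Minkowski's inequality in $r$. This reduces \eqref{eq:model} to the case where $d$ is supported in a slab $\nu_0\leq\nu<\nu_0+c\rho P$.

On this slab, we use Lemma \ref{lem:phase} $(ii)$ and Proposition \ref{prop:vardec}. They bound the left side of \eqref{eq:model} by $wR^{\frac{p-4}{2}+\e}\max_\tau S_p(\cB_\tau)^p\|d\|^p$. Here $\cB_\tau$ consists of the modes of the slab for which $\zeta(\xi_j)$ lies in a square $\tau$ of side $R^{-1/2}$. On $\cB_\tau$,
\begin{align*}
\osc\nu\lesssim\rho PR^{-\frac12}=\rho b,\qquad\osc Q_j(r_0)\lesssim P^2R^{-\frac12}+1\lesssim Pb.
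\end{align*}
Thus Lemma \ref{lem:geom} $(ii)$ gives $S_p(\cB_\tau)^p\lessapprox K^{(p-2)/4}$, and \eqref{eq:model} follows.

Next, we insert $\alpha_j^\pm(r)=\alpha_j^\pm(r_0)+\int_{r_0}^r\pa_r\alpha_j^\pm(y)\,dy$ in Lemma \ref{lem:phase} $(i)$. We apply \eqref{eq:model} with $d_j=a_j\alpha_j^\pm(r_0)$ and, for each $y\in I$, with $d_j=a_j\pa_r\alpha_j^\pm(y)$. By Minkowski's inequality,
\begin{align*}
\int_I\|V_P(\cdot,r)\|_p^p\,r\,dr\lessapprox M(P)\Big(\sum_{j\in\cB_I}|a_j|^2\Big)^{\frac p2}.
\end{align*}
By \eqref{eq:QonI} and Lemma \ref{lem:geom} $(i)$, each $j$ belongs to $O(1)$ of the sets $\cB_I$. We sum over $I$ and use \eqref{eq:MP} with $P\leq6b_1$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Proposition \ref{prop:main}]
There are $O(\log\La)$ values of $\rho$ and of $P$. So it suffices to combine Lemma \ref{lem:centre} with Propositions \ref{prop:V0} and \ref{prop:VP}.
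\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ be a combination of eigenfunctions with $\La\leq\la_j<2\La$. It is enough to prove
\begin{align}\label{eq:dyadic}
\|e^{it\Delta}f\|_{L^p([0,1]\times\D)}\lessapprox\La^{s(p)}\|f\|_{L^2}
\end{align}
for large $\La$, because the remaining eigenfunctions span a finite-dimensional space. Since $\La^{-2/3}\lesssim\delta\leq1$,
\begin{align*}
M\lesssim\La^{\frac{p-2}{3}}\quad\Big(4\leq p\leq\frac{22}5\Big),\qquad M\leq\La^{\frac{3p-10}{4}}\quad\Big(\frac{22}5\leq p\leq6\Big).
\end{align*}
In both cases $M\lesssim\La^{ps(p)}$. There are $O(\log\La)$ values of $\delta$, so \eqref{eq:round} and Proposition \ref{prop:main} give \eqref{eq:dyadic} for $4\leq p\leq6$. For $2\leq p\leq4$, we interpolate with the conservation of the $L^2$ norm.

The Dirichlet heat kernel is dominated by the free one, and hence
\begin{align}\label{eq:heat}
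\|e^{\La^{-2}\Delta}\|_{L^{p_1}\to L^{p_2}}\lesssim\La^{\frac2{p_1}-\frac2{p_2}}\qquad(p_1\leq p_2).
\end{align}
We can write $f=e^{\La^{-2}\Delta}g$, where $g$ has the same spectral localization and $\|g\|_{L^2}\sim\|f\|_{L^2}$. Thus \eqref{eq:heat} gives \eqref{eq:dyadic} for $p=\infty$. Interpolation with $p=6$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
Let $f=\varphi_j(r)e^{i\nu\theta}$ with $j=(\nu,1)$ and $\nu\gg1$. By Proposition \ref{prop:zeros} $(i)$, $E_j-\nu^2\lesssim\nu^{4/3}$. Since $\nu^2\|f/r\|_{L^2}^2\leq\|\nabla f\|_{L^2}^2=E_j$, we get
\begin{align*}
\int_\D(r^{-2}-1)|f|^2\lesssim\nu^{-\frac23}.
\end{align*}
So at least half of the mass of $f$ lies in a layer $1-r\lesssim\nu^{-2/3}$. H\"older's inequality gives $\|e^{it\Delta}f\|_{L^p}=\|f\|_{L^p}\gtrsim\nu^{\frac23(\frac12-\frac1p)}$. Hence $s\geq\frac13-\frac2{3p}$, and in particular $s\geq0$.

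Next, let $f(y)=\La\phi(\La y)$, where $\phi\in C_c^\infty(\D)$ and $\|\phi\|_{L^2}=1$. Then $\|f\|_{H^s_D}\lesssim\La^s$. For $0\leq t\leq c'\La^{-2}$ with $c'$ small, we have $\|e^{it\Delta}f-f\|_{L^2}\leq t\|\Delta f\|_{L^2}\leq1/2$. For these $t$, H\"older's inequality on $\{|y|\leq\La^{-1}\}$ gives $\|e^{it\Delta}f\|_{L^p}\gtrsim\La^{1-2/p}$. Hence $s\geq1-\frac2p-\frac2q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The negative statements are contained in Theorem \ref{thm:opt}. For $(i)$, interpolate \eqref{eq:dyadic} at $p=22/5$ with the $L^\infty_tL^2_x$ bound, and use H\"older's inequality in $t$. For $(ii)$, interpolate \eqref{eq:dyadic} at $p=6$ with the $L^\infty_tL^2_x$ bound, and use \eqref{eq:heat}.

For $(iii)$, \eqref{eq:dyadic} and \eqref{eq:heat} show that \eqref{eq:Str} holds with $p=\infty$ if $s>s(q)+2/q$. If $m=2$, we take $q=22/5$, for which $s(q)+2/q=7/11$. If $m\geq3$, we take $q>2m$ with $1-2/q<s$. For $1/2<s<1$, the space $H^s_D$ consists of the functions whose extension by zero belongs to $H^s(\R^2)$. So the usual product estimate in $H^s\cap L^\infty$ holds. Let $X_T$ be the solution space in the statement. For $F(u)=|u|^{2m}u$, we obtain
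\begin{align*}
\|F(u)-F(v)\|_{L^1([0,T];H^s_D)}\lesssim T^{1-\frac{2m}{q}}\big(\|u\|_{X_T}+\|v\|_{X_T}\big)^{2m}\|u-v\|_{X_T}.
\end{align*}
By \eqref{eq:Str} and Minkowski's inequality, the Duhamel operator maps $L^1([0,T];H^s_D)$ to $X_T$, uniformly for $T\leq1$. The contraction principle now applies as in \cite{BGT2}. The same estimate gives uniqueness and Lipschitz dependence.
\end{proof}

\appendix

\section{Auxiliary results}

\subsection{Asymptotic behavior of Bessel functions and their zeros}

At and beyond the turning point, we use the following consequence of \cite[Proposition 3.1]{TT} (see also \cite[Proposition A.1]{T}): for $z\geq8$, $\nu\geq0$ and every $N$,
\begin{align}\label{eq:Airy}
|J_\nu(z)|\leq C_Nz^{-\frac13}\big(1+z^{-\frac13}\max(\nu-z,0)\big)^{-N}.
\end{align}
In the oscillatory zone, we need symbolic estimates in the argument as well as in the order. For $z>\nu\geq0$, put $\varpi=\sqrt{z^2-\nu^2}$ and
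\begin{align}\label{eq:h}
h(z,\nu)=\varpi-\nu\arccos\frac\nu z=\int_0^\varpi\frac{y^2}{y^2+\nu^2}\,dy.
\end{align}
Then $\pa_zh=\varpi/z$ and $h\sim\varpi^3/z^2\sim z(1-\nu/z)^{3/2}$.

\begin{prop}\label{prop:Hankel}
For $z>\nu\geq0$, we have $H^{(1)}_\nu(z)=e^{ih(z,\nu)}\cH(\varpi,\nu)$, where
\begin{align*}
|\pa_\varpi^l\pa_\nu^n\cH(\varpi,\nu)|\leq C_{l,n}\varpi^{-\frac12-l-\frac{3n}{2}}\qquad(l,n\geq0).
\end{align*}
\end{prop}

\begin{proof}
We start from the formula \cite[(10.9.18)]{DLMF}
\begin{align*}
H_\nu^{(1)}(z)=\frac1{\pi i}\int_{-\infty}^{\infty+\pi i}e^{z\sinh y-\nu y}\,dy,
\end{align*}
and substitute $y=i\arccos(\nu/z)+u$. This gives
\begin{align*}
\cH(\varpi,\nu)=\frac1{\pi i}\int_\Gamma e^{i\varpi(\cosh u-1)+\nu(\sinh u-u)}\,du.
\end{align*}
For all $z>\nu\geq0$, we may take $\Gamma=\{a+ig(a)\mid a\in\R\}$, where
\begin{align*}
g(a)=\min(\sqrt3a,2\pi/3)\quad(a\geq0),\qquad g(a)=\tfrac14\max(a,-1)\quad(a\leq0).
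\end{align*}
Let $\sigma=\cosh a-1$. On $\Gamma$,
\begin{align*}
\operatorname{Re}\big(i(\cosh u-1)\big)=-\sinh a\sin g\leq-c'\sigma,\qquad
\operatorname{Re}(\sinh u-u)=\sinh a\cos g-a\leq0,
\end{align*}
with an absolute constant $c'>0$. To check the second inequality for $a>0$, we may assume $g\leq\pi/2$, and then $\sinh a\cos g\leq a\cosh a\cos(\sqrt3a)\leq ae^{-a^2}$. For $a<0$, it follows from $\sinh|a|\geq|a|(1+a^2/6)$ and $\cos g\geq1-\min(a^2,1)/32$.

Moreover, $|\cosh u-1|\lesssim\sigma$, $|\sinh u-u|\lesssim\sigma^{3/2}$ and $|du|\lesssim\sigma^{-1/2}|d\sigma|$. Differentiating under the integral sign, we bound the derivative by a multiple of $\int_0^\infty\sigma^{l+\frac{3n}2-\frac12}e^{-c'\varpi\sigma}d\sigma$.
\end{proof}

Write $H_\nu^{(1)}(z)=|H^{(1)}_\nu(z)|e^{i\vartheta(z,\nu)}$, with $\vartheta$ continuous and $\vartheta(+0,\nu)=-\pi/2$. By \cite[\S10.18]{DLMF},
\begin{align*}
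\pa_z\vartheta=\frac{2}{\pi z|H_\nu^{(1)}(z)|^2},\qquad\vartheta=z-\frac{\pi\nu}2-\frac\pi4+o(1)\quad(z\to\infty).
\end{align*}
For real $\nu\geq0$ and $\kappa\geq1$, define $\la=\la(\nu,\kappa)$ by $\vartheta(\la,\nu)=\pi(\kappa-\frac12)$. Then $\la(j)=\la_j$ at integer points.

\begin{prop}\label{prop:zeros}
$(i)$ We have $\la>\nu$ and $\pi(\kappa-\frac14)\leq h(\la,\nu)\leq\pi\kappa$. In particular, $\kappa\sim\la(1-\nu/\la)^{3/2}$ and $\la\sim\nu+\kappa$.

\noindent$(ii)$ The function $G=\la^2-\nu^2$ satisfies $\pa_\kappa G\sim G/\kappa$ and $|\pa_\nu^n\pa_\kappa^lG|\leq C_{l,n}G\la^{-n}\kappa^{-l}$.

\noindent$(iii)$ We have $c_j^2\lesssim\la_j(1-\mu_j)^{-1/2}$.
\end{prop}

\begin{proof}
The function $\varpi|H_\nu^{(1)}(z)|^2$ increases to $2/\pi$ on $z>\nu$. This is in \cite[\S13.74]{W}; for $\nu<1/2$ it follows from the fact, proved there, that $z|H_\nu^{(1)}(z)|^2$ is increasing. Hence
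\begin{align*}
m(z):=\frac{\pa_z\vartheta}{\pa_zh}=\frac2{\pi\varpi|H^{(1)}_\nu(z)|^2}
\end{align*}
decreases to $1$. So $\vartheta-h$ increases on $z>\nu$, from a value at least $-\pi/2$ to the limit $-\pi/4$. This proves $(i)$. It also gives
\begin{align*}
(m(z)-1)h(z,\nu)\leq\int_\nu^z(m-1)\,\pa_zh\,dz'\leq\frac\pi4.
\end{align*}
Thus $1\leq m(\la)\leq4/3$, and $|\cH|\sim\varpi^{-1/2}$ at $z=\la$.

To prove $(ii)$, we regard $h$ and $\vartheta$ as functions of $(\varpi,\nu)$. We have $|\pa_\varpi^l\pa_\nu^nh|\lesssim h\varpi^{-l}z^{-n}$. For $\nu\geq\varpi$ this follows from the integral in \eqref{eq:h}. For $\nu\leq\varpi$ it follows from $h=\varpi-\nu(\frac\pi2-\arctan\frac\nu\varpi)$. At $z=\la$, we have $\varpi^3\sim\kappa\la^2\geq\la^2$. So Proposition \ref{prop:Hankel} bounds the derivatives of $\vartheta-h=\arg\cH$ by $C\varpi^{-l}\la^{-n}$. Therefore
\begin{align*}
|\pa_\varpi^l\pa_\nu^n\vartheta|\lesssim\kappa\varpi^{-l}\la^{-n}\quad(l+n\geq1),\qquad\pa_\varpi\vartheta=m\varpi^2/\la^2\sim\kappa/\varpi.
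\end{align*}
Implicit differentiation of $\vartheta=\pi(\kappa-\frac12)$ yields $\pa_\kappa\varpi\sim\varpi/\kappa$ and $|\pa_\nu^n\pa_\kappa^l\varpi|\lesssim\varpi\la^{-n}\kappa^{-l}$. Since $G=\varpi^2$, this proves $(ii)$.

Finally, $c_j^{-2}=\pi J_\nu'(\la_j)^2$ and $|J_\nu'(\la_j)|=|H^{(1)}_\nu(\la_j)|\,\pa_z\vartheta$. Hence $c_j^2\sim\la_j^2/\varpi$, which gives $(iii)$.
\end{proof}

\subsection{Decoupling inequalities}

We use the theorem of Bourgain--Demeter in the following form.

\begin{thm}[{\cite[Theorem 1.1 and Section 7]{BD}}]\label{thm:BD}
Let $d\in\{1,2\}$, $2\leq p<\infty$ and $A\geq1$. Let $\phi\in C^4([0,1]^d;\R)$ satisfy $|\pa^\alpha\phi|\leq A$ for $2\leq|\alpha|\leq4$, and suppose that $D^2\phi\geq A^{-1}$ or $D^2\phi\leq-A^{-1}$. Divide $[0,1)^d$ into cubes $\tau$ of side $1/N$. If the Fourier transform of $F_\tau\in L^p(\R^{d+1})$ is supported in $\{(\zeta,\sigma)\mid\zeta\in\tau,\ |\sigma-\phi(\zeta)|\leq AN^{-2}\}$, then
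\begin{align*}
\Big\|\sum_\tau F_\tau\Big\|_{L^p}\leq C_{A,p,\e}N^{\e+\max(0,\frac d2-\frac{d+2}p)}\Big(\sum_\tau\|F_\tau\|_{L^p}^2\Big)^{\frac12}.
\end{align*}
\end{thm}

Below, $\eta$ is a nonzero Schwartz function on a Euclidean space whose Fourier transform is supported in the unit cube $[0,1]^n$. The cubes $\tau$ are half-open. Thus, for a finite set of frequencies, multiplication by $\eta(y/T)$ with $T$ large moves no frequency out of its cube.

\begin{lem}\label{lem:dec}
Let $\Xi\subset\Z^d$ be finite and let $\ell$ be a real linear form. In $(i)$ and $(ii)$, suppose that $\ell(\Xi)$ is covered by $N$ consecutive half-open intervals of length $L$. Let $f$ be a trigonometric polynomial with spectrum in $\Xi$, and let $f=\sum_nf_n$ be the corresponding decomposition.

\noindent$(i)$ For $2\leq p\leq\infty$, we have $\|f\|_p\lesssim N^{\frac12-\frac1p}(\sum_n\|f_n\|_p^2)^{1/2}$.

\noindent$(ii)$ Suppose that $|\ell'-q(\ell)|\lesssim L^2$ on $\Xi$, for a real linear form $\ell'$ and a real quadratic polynomial $q$ with $|q''|\sim1$. Then $\|f\|_p\lesssim_\e N^\e(\sum_n\|f_n\|_p^2)^{1/2}$ for $2\leq p\leq6$.

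\noindent$(iii)$ Let $L_0>0$ and $\osc\ell\leq\La^CL_0$ on $\Xi$. Suppose that for each $\Xi'\subset\Xi$, with $L=\max(L_0,\osc_{\Xi'}\ell)$, there are $\ell'$ and $q$ as in $(ii)$ such that $|\ell'-q(\ell)|\lesssim L_0L$ on $\Xi'$, with uniform constants. Then, for $2\leq p\leq6$,
\begin{align*}
S_p(\Xi)\lessapprox\max\{S_p(\Xi')\mid\Xi'\subset\Xi,\ \osc_{\Xi'}\ell\leq L_0\}.
\end{align*}
\end{lem}

\begin{proof}
$(i)$ Let $\Pi_n$ be the multiplier $\chi_n(\ell(\xi))$, where the $\chi_n$ are translates of one smooth bump function of scale $L$, equal to $1$ on the $n$-th interval. Each $\Pi_n$ is an integral of translations against a function of bounded $L^1$ norm, and the supports of the $\chi_n$ have bounded overlap. So the map $(g_n)\mapsto\sum_n\Pi_ng_n$ has norm $O(1)$ from $\ell^2(L^2)$ to $L^2$, and norm $O(N^{1/2})$ from $\ell^2(L^\infty)$ to $L^\infty$. We interpolate and take $g_n=f_n$.

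$(ii)$ Let $y_0$ be the left end of the first interval, and put $\zeta=(\ell-y_0)/(NL)$ and $\sigma=\ell'/(NL)^2$. For each $x\in\T^d$ and large $T$, we apply Theorem \ref{thm:BD} to
\begin{align*}
\R^2\ni y\mapsto\eta(y/T)\sum_{\xi\in\Xi}\widehat f(\xi)e^{i(\xi\cdot x+y_1\zeta(\xi)+y_2\sigma(\xi))}.
\end{align*}
Then we take the $L^p$ norm in $x$ and use Minkowski's inequality. Up to a factor of modulus one, the sum is a translate of $f$, and similarly for each $f_n$. The claim follows.

$(iii)$ We apply $(ii)$ with intervals of length $(L_0L)^{1/2}$. This replaces $L/L_0$ by its square root. After $n$ steps and the triangle inequality, the total cost is $O(\La^{n\e+2^{-n}C})$. We first take $n$ large and then $\e$ small.
\end{proof}

\begin{prop}\label{prop:vardec}
Let $4\leq p<\infty$ and $A\geq1$. Let $\psi\in C^\infty([0,1]\times[0,1]^2;\R)$ satisfy
\begin{align*}
|\pa_z^l\pa_\zeta^\alpha\psi(z,\zeta)|\leq A\qquad(l=1,2,\ \ 2\leq|\alpha|\leq4),
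\end{align*}
and suppose that $D^2_\zeta\pa_z\psi\geq A^{-1}$ or $D^2_\zeta\pa_z\psi\leq-A^{-1}$. Let $\Xi\subset\Z^2$ be finite, and let $\zeta:\R^2\to\R^2$ be an affine map with $\zeta(\Xi)\subset[0,1)^2$. Then, for $R\geq1$,
\begin{align*}
\Big(\int_0^1\Big\|\sum_{\xi\in\Xi}a_\xi e^{i(\xi\cdot x+R\psi(z,\zeta(\xi)))}\Big\|_p^pdz\Big)^{\frac1p}
\leq C_{A,p,\e}R^{\frac12-\frac2p+\e}\max_\tau S_p(\Xi\cap\zeta^{-1}(\tau))\,\|a\|,
\end{align*}
where $\tau$ runs over all squares of side $R^{-1/2}$ with sides parallel to the axes.
\end{prop}

\begin{proof}
For a real function $\phi$, we write $e^{i\phi}g$ for the Fourier multiplier $e^{i\phi(\zeta(\xi))}$ applied to $g$. Suppose that $\zeta$ maps the spectrum of $g$ into a square of side $\beta$ on which $|D^2\phi|\leq B\beta^{-2}$. Then
\begin{align}\label{eq:mult}
\|e^{i\phi}g\|_p\lesssim(1+B)^2\|g\|_p.
\end{align}
Indeed, the affine Taylor polynomial of $\phi$ only translates $g$ and multiplies it by a constant of modulus one. After removing it and rescaling the square, the multiplier extends to a function with $H^2(\R^2)$ norm $O((1+B)^2)$. This is the Fourier transform of an integrable function, so the operator is an integral of translations.

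Let $D(R)$ be the best constant in place of $C_{A,p,\e}R^{\frac12-\frac2p+\e}$, over all $\psi$, $\Xi$ and $\zeta$ with the given $A$. The triangle inequality gives $D(R)\lesssim R^{1/2}$. Let $R\geq16$ and $N=\lceil R^{1/4}\rceil$, and divide $[0,1)^2$ into squares $\tau$ of side $1/N$. Write $f=\sum a_\xi e^{i\xi\cdot x}=\sum_\tau f_\tau$ and $W(z)=e^{iR\psi(z,\cdot)}$.

Fix $z_0\in[0,1]$, and put $\phi=\pa_z\psi(z_0,\cdot)$ and $g=W(z_0)f$. For $z\in[0,1]$ with $|z-z_0|\leq N^2/R$, the Hessian in $\zeta$ of $R(\psi(z,\cdot)-\psi(z_0,\cdot)-(z-z_0)\phi)$ is $O(N^4/R)=O(1)$. By \eqref{eq:mult},
\begin{align*}
\|W(z)f\|_p\lesssim\|e^{iR(z-z_0)\phi}g\|_p.
\end{align*}
Take a Schwartz function $\eta_1$ on $\R$ with $|\eta_1|\geq1$ on $[-1,1]$ and with Fourier support in $[-\frac12,\frac12]$. For large $T$, we apply Theorem \ref{thm:BD} to
\begin{align*}
\R^2\times\R\ni(y,y')\mapsto\eta(y/T)\eta_1(y'/N^2)\sum_{\xi\in\Xi}\widehat g(\xi)e^{i(\xi\cdot x+y\cdot\zeta(\xi)+y'\phi(\zeta(\xi)))},
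\end{align*}
and take the $L^p$ norm in $x$. By \eqref{eq:mult}, $\|e^{iy'\phi}g_\tau\|_p\lesssim(1+|y'|/N^2)^2\|g_\tau\|_p$. Hence
\begin{align*}
\frac{R}{N^2}\int_{z\in[0,1],\,|z-z_0|\leq N^2/R}\|W(z)f\|_p^p\,dz\lesssim N^{p-4+\e}\Big(\sum_\tau\|W(z_0)f_\tau\|_p^2\Big)^{\frac p2}.
\end{align*}
We integrate over $z_0\in[0,1]$, recalling that $N^2/R\leq1$. By Minkowski's inequality,
\begin{align*}
\|Wf\|_{L^p([0,1]\times\T^2)}\lesssim N^{1-\frac4p+\e}\Big(\sum_\tau\|Wf_\tau\|_{L^p([0,1]\times\T^2)}^2\Big)^{\frac12}.
\end{align*}

Let $\zeta_\tau$ be the lower left corner of $\tau$. The phase $N^2\psi(z,\zeta_\tau+\zeta'/N)$ satisfies the assumptions with the same $A$, and its large parameter is $R/N^2$. A square of side $(R/N^2)^{-1/2}$ in $\zeta'$ is a square of side $R^{-1/2}$ in $\zeta$. Therefore
\begin{align*}
D(R)\leq C_\e N^{1-\frac4p+\e}D(R/N^2),\qquad1\leq R/N^2\leq R^{\frac12}.
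\end{align*}
After $O(\log\log R)$ iterations the parameter is at most $16$, and the product of the numbers $N$ is at most $R^{1/2}$. Since $C_\e^{O(\log\log R)}\lesssim_\e R^\e$, the proposition follows.
\end{proof}

\end{document}
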